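\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{times,hyperref}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}

\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\bbN}{\mathbf{N}}
\newcommand{\bbR}{\mathbf{R}}
\newcommand{\bbZ}{\mathbf{Z}}
\newcommand{\G}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}

\begin{document}

\title[Divergence of ergodic averages over balls]{Divergence of ergodic averages over balls in a group of intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
Let $\G$ be a finitely generated group, let $B_n$ be the ball of radius $n$ in a word metric, and let $T$ be a measure-preserving action of $\G$ on a probability space. If $\G$ has polynomial growth, then the averages
\[\frac{1}{|B_n|}\sum_{g\in B_n} f(T^gx) \qquad (n\ge 1)\]
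converge almost everywhere for every integrable $f$. We show that subexponential growth is not enough. In our example $T$ is a Bernoulli shift, $f$ is an indicator function, and the averages diverge almost everywhere even when $n$ is restricted to powers of two. So the pointwise ball averaging problem has a negative answer for groups of intermediate growth.

The group is generated by orthogonal operators that are assembled one scale at a time, and the action lives on a Gaussian measure space.
\end{abstract}

Let $\G$ be an infinite group with a finite symmetric generating set $S$ that contains the identity, and let $B_n := S^n$. Given a measure-preserving action $T$ of $\G$ on a probability space $(X,\mu)$ and an integrable function $f$, the `ball averages' are
\begin{equation}\label{eq:aves}
\frac{1}{|B_n|}\sum_{g\in B_n} f(T^gx) \qquad (x\in X,\ n\ge 1).
\end{equation}
For $\G = \bbZ$ they converge almost everywhere by Birkhoff's theorem, and for $\G = \bbZ^d$ by Wiener's~\cite{Wie39}. Deciding how far this extends is known as the ball averaging problem. Nevo's survey~\cite{Nev06} gives a thorough account of it.

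What is known depends mainly on how fast $|B_n|$ grows.
\begin{itemize}
\item[i.] If the growth is polynomial, then~\eqref{eq:aves} converges almost everywhere for all $f \in L^1(\mu)$. The maximal inequality comes from volume doubling, as in Calder\'on's work~\cite{Cal53}, and the balls form a F\o lner sequence. Tessera~\cite{Tes07} and Breuillard~\cite{Bre14} have extended this to all compactly generated locally compact groups of polynomial growth.
\item[ii.] If the growth is exponential, then the outermost sphere can hold a fixed share of the ball, and convergence can fail for reasons of parity. This already happens when each standard generator of a free group swaps two points. For free groups, convergence is restored along even radii when $f \in L^p$ with $p > 1$~\cite{NevSte94}, and also when $f \in L\log L$~\cite{Buf02}, but not for all $f \in L^1$~\cite{Tao15}.
\item[iii.] If the growth is subexponential, then some subsequence of the balls is F\o lner, and a further subsequence is tempered. Along that subsequence,~\eqref{eq:aves} converges almost everywhere for all $f \in L^1(\mu)$ by Lindenstrauss' theorem~\cite{Lin01}. This argument offers no bound on the gaps between the radii.
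\end{itemize}

Grigorchuk~\cite{Gri84} discovered that there are groups of intermediate growth, meaning growth that is subexponential but not polynomial. For these groups volume doubling fails, so the proof in (i) is not available. On the other hand, most spheres hold a vanishing share of their balls, so the simple obstruction in (ii) disappears at most radii. As far as I know, it has been open whether the pointwise ergodic theorem for balls extends to all groups of subexponential growth, even for bounded functions.

We show that it does not, and that the failure can be as severe as possible.

\begin{thm}
There are a group $\G$ of intermediate growth and a finite symmetric generating set of $\G$ with the following property. Let $T$ be the Bernoulli shift action on $X = [0,1]^\G$, and let $\mu$ be the product of Lebesgue measures. For every $\eps > 0$ there is a measurable set $A\subset X$ such that
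\begin{itemize}
\item[i.] $\mu(A) < \eps$, and
\item[ii.] whenever $r_1 < r_2 < \dots$ are positive integers with $\sup_l r_{l+1}/r_l < \infty$, the averages
\[\frac{1}{|B_{r_l}|}\sum_{g\in B_{r_l}} 1_A(T^gx) \qquad (l\ge 1)\]
have limit supremum $1$ and limit infimum $0$ for almost every $x$.
\end{itemize}
\end{thm}

\begin{rmk}
The case $r_l = l$ is the full sequence~\eqref{eq:aves}. The general case shows that, for this group, the radii supplied by Lindenstrauss' theorem cannot have bounded ratios. Since Bernoulli shifts are mixing, the averages in the theorem do converge in $L^2$.
\end{rmk}

The outline of the proof resembles Austin's construction of non-convergent double ergodic averages~\cite{Aus24}. He works in a Hilbert space with finite dimensional blocks attached to rapidly increasing times, each time chosen so late that the earlier blocks no longer matter. He adjoins a reflection made from these blocks, and only at the end passes to a Gaussian measure space. We do the same, but give the reflection a different job. In~\cite{Aus24} it redirects a single orbit. Here it is one of the generators of $\G$, and the sign patterns produced by its conjugates decide which elements are typical in a ball.

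Several other ideas have clear precedents. Kassabov and Pak~\cite{KasPak13} control growth by taking diagonal products of finite groups that approximate Grigorchuk's group, and we follow them in this. Our limiting group is one of the wreath products of Bartholdi and Erschler~\cite{BarErs12}. The counting in Step 2 below adapts the familiar fact that most elements of a large ball in the lamplighter group have moved the lamplighter a long way (compare~\cite{LyoPemPer96}). This makes our ball averages resemble the divergent moving averages of Bellow, Jones and Rosenblatt~\cite{BelJonRos90}. Finally, deducing pointwise divergence from Hilbert space geometry by means of Gaussian variables is the principle behind Bourgain's entropy criterion~\cite{Bou88}.

We begin with the Hilbert space statement. It says that many different balls carry one fixed vector a definite distance along mutually orthogonal directions. The number of such balls may be chosen after that distance is known.

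\begin{prop}
Let $L:\bbN\times (0,1)\to\bbN$ be any function. There are a group $\G$ of intermediate growth with a finite symmetric generating set, a countable free $\G$-set $Y$ with infinitely many orbits, and a unit vector $\xi$ in the real Hilbert space $\ell^2(Y)$ with the following property. Let $\pi$ be the permutation representation on $\ell^2(Y)$. For each $k\ge 1$ there are $\delta_k \in (0,1)$, an integer $N_k \ge k$, and unit vectors $e_{k,n} \in \ell^2(Y)$ indexed by the integers $N_k \le n \le L(k,\delta_k)N_k$, such that
\begin{itemize}
\item[i$^\prime$.] $e_{k,n}$ and $e_{k,n'}$ are orthogonal whenever $|n-n'|\ge N_k$, and
\item[ii$^\prime$.] $\langle \pi(g)\xi,e_{k,n}\rangle \ge \delta_k$ for all but at most $|B_n|/k$ of the elements $g \in B_n$.
\end{itemize}
\end{prop}

\begin{proof}\emph{Step 1.}\quad All the groups that we construct are generated by five involutions called $a$, $b$, $c$, $d$ and $W$. By a \emph{word of length $n$} we mean an expression
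\begin{equation}\label{eq:word}
u = W^{\eps_n}s_nW^{\eps_{n-1}}\cdots W^{\eps_1}s_1W^{\eps_0}, \qquad s_t \in \{1,a,b,c,d\},\ \eps_t \in \{0,1\}.
\end{equation}
In any such group $G$ we take the values of the words of length $1$ as our generating set. It is symmetric and contains the identity, and the ball $B_n(G)$ consists of the values of the words of length $n$. Two words $u$ and $u'$ of length $n$ have the same value exactly when $u^{-1}u'$, which is a word of length $2n$, is trivial.

For an integer $i$, refer to the pair $\{i-1,i\}$ as the \emph{edge} $i$. Label each odd edge by $a$. Label each even edge $i \ne 0$ by two of the letters $b$, $c$, $d$: omit $d$, $c$ or $b$ according as the exponent of $2$ in $i$ is congruent to $1$, $2$ or $0$ modulo $3$. A letter acts by swapping the ends of every edge that carries it, and fixing all other points. We use these labels in three ways.

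First keep only the edges $i \ge 1$, so that the letters permute $\{0,1,2,\dots\}$. This is the action of the first Grigorchuk group on the orbit of the ray $1^\infty$: see, for instance,~\cite[Section 4.1]{BarNekZhe22}. Regard these permutations as orthogonal operators on $\ell^2(\{0,1,2,\dots\})$. Call the point $0$ \emph{marked}, and let $W$ reverse the basis vector at the marked point and fix the other basis vectors. The five operators generate a group $\Lambda$, which is the permutational wreath product of $\bbZ/2\bbZ$ by Grigorchuk's group over this orbit. Bartholdi and Erschler~\cite{BarErs12} prove that its balls have size at most $\exp(Cn^\alpha)$ for some constants $C$ and $\alpha < 1$. We need only the consequence that
\begin{equation}\label{eq:BE}
v(n) := |B_n(\Lambda)| = e^{o(n)}.
\end{equation}

Next let $q\ge 2$ be a power of $2$. Use all the edges of $\bbZ$, but give every edge $i \in q\bbZ$ the labels $b$ and $c$ in place of any that it had before. The resulting permutations of $\bbZ$ commute with both $y\mapsto y+q$ and $y \mapsto -1-y$. Mark the two points $-1$ and $0$, and let $W$ reverse the basis vectors at these points. This gives a group $G_q$ of orthogonal operators on $\ell^2(\bbZ)$.

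Lastly, let $M$ be a multiple of $q$. Reduce those permutations and the two marked points modulo $M$, and define $W$ in the same way. This gives a finite group $G_{q,M}$ of orthogonal operators on $\ell^2(\bbZ/M\bbZ)$.

In each model, the word~\eqref{eq:word} moves a point $y$ along the \emph{path} $y_0 := y$, $y_t := s_ty_{t-1}$. It sends the basis vector at $y$ to plus or minus the basis vector at $y_n$, with one change of sign for each $t$ such that $\eps_t = 1$ and $y_t$ is marked. We need two comparisons for a word $u$ of length $n$:
\begin{itemize}
\item[(A)] if $q > 2n$ and $u$ is trivial in $\Lambda$, then $u$ is trivial in $G_q$;
\item[(B)] if $M > n+1$, then $u$ is trivial in $G_q$ if and only if it is trivial in $G_{q,M}$.
\end{itemize}

To prove (A), note that the path of $y \in \bbZ$ depends only on the labels of $2n$ consecutive edges. These lie in $(i-q,i+q)$ for some $i \in q\bbZ$. The labels on that interval agree with the labels of the half-line on $(2^j - q,2^j+q)$, for any large $j \equiv 1 \bmod 3$. Since $u$ is trivial in $\Lambda$, the path therefore returns to $y$. If it avoids the marked points, then there is no change of sign. Otherwise it depends only on edges in $(-q,q)$. In that case the folding map $y\mapsto \max\{y,-1-y\}$ turns it into a path of $u$ on the half-line with the same changes of sign, and so the total sign is again positive.

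For (B), a path in $\bbZ$ has diameter at most $n$. So it is closed if and only if it is closed modulo $M$, and it meets at most one of the sets $\{-1,0\} + jM$ with $j \in \bbZ$. After a translation by a multiple of $M$ we may take that set to be $\{-1,0\}$. Hence negative signs occur in one model if and only if they occur in the other.

\vspace{7pt}

\emph{Step 2.}\quad Fix $q$. For $g \in G_q$, let $\ol{g}$ be the underlying permutation of $\bbZ$, and define the \emph{displacement}
\[\|g\| := \sum_{y=1}^q|\ol{g}y - y|.\]
The summand depends only on $y$ modulo $q$, and $\ol{g}$ permutes the residue classes. Therefore $\|gh\| \le \|g\| + \|h\|$, and the sequence $D(n) := \max\{\|g\|:\ g \in B_n(G_q)\}$ is subadditive. Let
\[\lambda := \lim_{n\to\infty} D(n)/n = \inf_{n\ge 1} D(n)/n.\]
This number is positive. Indeed, the permutations $\ol{g}$ act transitively on $\bbZ$, so they form an infinite group. Those that preserve every residue class modulo $q$ have finite index, so one of them, say $\ol{h}$, is not the identity. Then $\|h^j\| = j\|h\| > 0$ for all $j\ge 1$.

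We claim that, for any $\kappa > 0$ and all sufficiently large $n$,
\begin{equation}\label{eq:typical}
\big|\big\{g \in B_n(G_q):\ \big|\|g\| - \lambda n\big| \ge \kappa n\big\}\big| \le 2^{-\kappa n/5q}\,|B_n(G_q)|.
\end{equation}
The reason is as follows:
\begin{quote}
A word can choose the sign of any point that it carries past the marked points. Paths that keep going in one direction bring more points past them than paths that turn back. Each extra pair of points doubles the number of available sign patterns, so almost the whole ball comes from words that travel at top speed.
\end{quote}

To make this exact, let $u$ be a word of length $n$. The path of $y$ fills an interval of integers $J(y)$, and $J(y+q) = J(y) + q$. Put
\[r(u) := \sum_{y=1}^q|J(y)| \qquad \hbox{and} \qquad O(u) := \{y \in \bbZ:\ J(y)\cap\{-1,0\}\ne \emptyset\}.\]
For each $y$, the number of $j \in \bbZ$ such that $J(y)+jq$ meets $\{-1,0\}$ differs from $|J(y)|/q$ by at most $2$. Therefore
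\begin{equation}\label{eq:O-size}
\big||O(u)| - r(u)/q\big| \le 2q.
\end{equation}

The set $O(u)$ is a disjoint union of pairs of the form $\{y,-1-y\}$. The sign that $u$ attaches to a point is positive outside $O(u)$ and constant on each of these pairs. Changing the exponent $\eps_t$ in~\eqref{eq:word} reverses the sign on exactly one pair, namely the pair whose paths are at the marked points at time $t$. Every pair in $O(u)$ arises in this way. So, if we fix $s_1$, \dots, $s_n$ and vary the exponents, we obtain exactly $2^{|O(u)|/2}$ elements of $G_q$.

Apply this first to a word whose value has displacement $D(n) \ge \lambda n$. That word has $r(u)\ge \lambda n$, so~\eqref{eq:O-size} gives
\begin{equation}\label{eq:lower}
|B_n(G_q)| \ge 2^{\lambda n/2q - q}.
\end{equation}

Now let $u$ be any word of length $n$, and let $g$ be its value. For each $y\in \{1,\dots,q\}$, choose a time at which its path is at $\min J(y)$ and a time at which it is at $\max J(y)$. These times cut $u$ into at most $2q+1$ pieces, with values $g_1$, \dots, $g_p$ and with lengths that add up to $n$. Since the path of $y$ visits both ends of $J(y)$, the absolute values of its increments over these pieces add up to at least
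\[2(|J(y)| - 1) - |\ol{g}y - y|.\]
At each time, the $q$ paths occupy a complete set of residues modulo $q$. So summing over $y$ gives
\begin{equation}\label{eq:turn-back}
2r(u) - 2q - \|g\| \le \|g_1\| + \cdots + \|g_p\| \le \lambda n + o(n).
\end{equation}
The error term is uniform in $u$, because $p$ is bounded and $D(l) = \lambda l + o(l)$.

If $\|g\| \le (\lambda - \kappa)n$, then~\eqref{eq:turn-back} shows that $r(u) \le (\lambda - \kappa/2)n + o(n)$. We can specify such an element $g$ by listing $\ol{g}y$ and $J(y)$ for $y = 1,\dots,q$, which determines $\ol{g}$ and $O(u)$, and then listing the signs on $O(u)$. There are at most $(2n+1)^{3q}$ choices for the first list. By~\eqref{eq:O-size}, the number of these elements is therefore at most
\[2^{(\lambda - \kappa/2)n/2q + o(n)}.\]
When $n$ is large, no element of $B_n(G_q)$ has $\|g\| \ge (\lambda + \kappa)n$. Comparison with~\eqref{eq:lower} now proves~\eqref{eq:typical}.

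\vspace{7pt}

\emph{Step 3.}\quad Next we build vectors that detect displacement. Keep $q$ and $\lambda$ as above, and let $K$ be a positive integer. Let $N$ be so large that $h := \lfloor \lambda N/3\rfloor$ is at least $\lambda N/4$, and let $M$ be a multiple of $q$ with
\begin{equation}\label{eq:M}
M > (\lambda + 2)(K+1)N.
\end{equation}
Let $\Sigma := \{-1,1\}^{\bbZ/q\bbZ}$. The group $G_{q,M}$ acts on the finite set $\Omega := \Sigma\times \bbZ/M\bbZ$ by
\[g\cdot(\sigma,z) := \Big(\sigma\circ \ol{g}^{\,-1},\ z + \sum_{y \in \bbZ/q\bbZ}\sigma(y)(\ol{g}y - y)\Big).\]
Here $\ol{g}$ is the underlying permutation of $\bbZ/M\bbZ$. The formula makes sense because $\ol{g}$ commutes with translation by $q$. It defines an action because $\ol{g'g}\,y - y = (\ol{g'}\,\ol{g}y - \ol{g}y) + (\ol{g}y - y)$.

Let $\phi \in \ell^2(\Omega)$ be the indicator function of $\Sigma\times [0,h)$, normalized to have norm $1$. For $N \le n \le KN$, let $\psi_n$ be the normalized indicator function of
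\[\Sigma\times [\lambda n - h,\ \lambda n + 2h).\]
These last intervals each contain $3h \le \lambda N$ integers, and they lie in $[0,M)$ by~\eqref{eq:M}. Hence
\begin{equation}\label{eq:orth}
\langle \psi_n,\psi_{n'}\rangle = 0 \qquad \hbox{if}\ |n-n'|\ge N.
\end{equation}

Set $\kappa := \lambda/4K$, so that $\kappa n \le h$ for all $n \le KN$. Suppose that $N \le n \le KN$, and that $u$ is a word whose value $g$ in $G_q$ satisfies $\big|\|g\| - \lambda n\big| < \kappa n$. Choose $\sigma \in \Sigma$ so that $\sigma(y)(\ol{g}y - y) \ge 0$ for all $y \in \bbZ$. Then $u$ adds exactly $\|g\|$ to the second coordinate of every point $(\sigma,z)$. So it carries the $h$ points of $\{\sigma\}\times [0,h)$ into the support of $\psi_n$. Since both vectors are non-negative, it follows that
\begin{equation}\label{eq:detect}
\langle u\phi,\psi_n\rangle \ge \frac{h}{\sqrt{2^qh}\,\sqrt{3\cdot 2^qh}} \ge 2^{-q-1}.
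\end{equation}
This bound does not depend on $K$.

\vspace{7pt}

\emph{Step 4.}\quad We now choose the scales. Suppose that $R_j$, $q_j$, $K_j$, $N_j$ and $M_j$ have been chosen for all $j < k$. Write $F_j := G_{q_j,M_j}$, and let $P_k := \prod_{j < k}|F_j|$, so that $P_1 = 1$.

By~\eqref{eq:BE}, we can choose a positive integer $R_k$ that exceeds $R_j$ and $K_jN_j$ for all $j < k$ and satisfies
\begin{equation}\label{eq:R}
P_k\,v(R_k) \le e^{R_k/k}.
\end{equation}
Let $q_k > 4R_k$ be a power of $2$, let $\lambda_k$ be the corresponding constant from Step 2, and put
\[\delta_k := 2^{-k/2 - q_k - 2}, \qquad K_k := L(k,\delta_k), \qquad \kappa_k := \lambda_k/4K_k.\]
Choose $N_k\ge k$ large enough for Step 3, and so large that every $n\ge N_k$ satisfies~\eqref{eq:typical} with $q = q_k$ and $\kappa = \kappa_k$ and also satisfies
\begin{equation}\label{eq:N}
P_k\,v(n)\,2^{-\kappa_kn/5q_k} \le \frac{1}{k} \qquad \hbox{and} \qquad |B_n(G_{q_k})| \ge n^k.
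\end{equation}
This is possible by~\eqref{eq:BE} and~\eqref{eq:lower}. Finally, choose $M_k$ as in~\eqref{eq:M}. Let $\Omega_k$, $\phi_k$ and $\psi_{k,n}$ be the objects that Step 3 produces from these parameters.

Let the five letters act simultaneously on all the blocks of $\bigoplus_{k\ge 1}\ell^2(\bbZ/M_k\bbZ)$. In particular,
\[W = 1 - 2Q_1 - 2Q_2 - \cdots,\]
where $Q_k$ projects onto the span of the two marked basis vectors in block $k$. Define $\G$ to be the group generated by these five orthogonal operators, and write $B_n := B_n(\G)$. Thus $\G$ is a subgroup of $\prod_k F_k$ that maps onto each factor.

\vspace{7pt}

\emph{Step 5.}\quad Suppose that two words of length $n \le R_k$ have the same value in $\Lambda$. For every $j\ge k$ we have $M_j\ge q_j > 4n$, so (A) and (B) show that they also have the same value in $F_j$. Consequently:
\begin{itemize}
\item[(C)] for $n \le R_k$, the value in $\G$ of a word of length $n$ is determined by its values in $F_1$, \dots, $F_{k-1}$ and $\Lambda$.
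\end{itemize}
Together with~\eqref{eq:R}, this gives $|B_{R_k}| \le e^{R_k/k}$ for all $k$. The sequence $|B_n|$ is submultiplicative, so $\G$ has subexponential growth.

Now let $N_k \le n \le K_kN_k$. Then $M_k > 2n+1$, so (B) lets us identify $B_n(F_k)$ with $B_n(G_{q_k})$. This gives a surjection
\[B_n \to B_n(G_{q_k}).\]
By the second inequality in~\eqref{eq:N}, it follows that $|B_{N_k}| \ge N_k^k$ for all $k$. So $\G$ does not have polynomial growth.

Since $n \le R_{k+1}$, property (C) also shows that every fibre of this surjection has at most $P_k\,v(n)$ elements. Call $g \in B_n$ \emph{exceptional} if its image belongs to the set on the left of~\eqref{eq:typical}, with $q = q_k$ and $\kappa = \kappa_k$. By~\eqref{eq:typical} and~\eqref{eq:N}, the number of exceptional elements is at most
\begin{equation}\label{eq:exceptional}
P_k\,v(n)\,2^{-\kappa_kn/5q_k}\,|B_n(G_{q_k})| \le |B_n|/k.
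\end{equation}
So at these radii neither the earlier blocks nor the later ones can disturb what is typical in block $k$.

\vspace{7pt}

\emph{Step 6.}\quad Let $\G$ act on $\Omega_k$ through $F_k$, and let $Y$ be the disjoint union of the sets $\Omega_k\times \G$ with their diagonal actions. This action is free and has infinitely many orbits. Having subexponential growth, $\G$ is amenable. So there are unit vectors $\zeta_k \in \ell^2(\G)$ such that $\langle g\zeta_k,\zeta_k\rangle \ge 1/2$ for all $g \in B_{K_kN_k}$. Define
\[\xi := \sum_{k\ge 1}2^{-k/2}\,\phi_k\otimes \zeta_k \qquad \hbox{and} \qquad e_{k,n} := \psi_{k,n}\otimes \zeta_k.\]
These are unit vectors in $\ell^2(Y)$, and (i$^\prime$) follows from~\eqref{eq:orth}. If $g \in B_n$ is not exceptional, then~\eqref{eq:detect} gives
\[\langle \pi(g)\xi,e_{k,n}\rangle = 2^{-k/2}\langle g\phi_k,\psi_{k,n}\rangle\langle g\zeta_k,\zeta_k\rangle \ge 2^{-k/2}\cdot 2^{-q_k-1}\cdot\frac{1}{2} = \delta_k.\]
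In view of~\eqref{eq:exceptional}, this is (ii$^\prime$).
\end{proof}

\begin{proof}[Proof of the theorem]
Let $p(k,\delta) > 0$ be the probability that a standard Gaussian variable exceeds $2k/\delta$, and let $m(k,\delta) := \lceil 2^k/p(k,\delta)\rceil$. Apply the proposition with $L(k,\delta) := k^{m(k,\delta)}$.

Let $X := \bbR^Y$, let $\mu$ be the product of standard Gaussian measures, and let $(T^gx)_y := x_{g^{-1}y}$. Since $Y$ is a union of countably many free orbits, this is the Bernoulli shift whose base is $\bbR^\bbN$ with Gaussian measure. That base is a standard atomless probability space, so the action is isomorphic to the one in the theorem.

For $\eta \in \ell^2(Y)$, let $\wh{\eta}(x) := \sum_y \eta(y)x_y$, with convergence in $L^2(\mu)$. These variables are jointly Gaussian and centred, and their covariances are the inner products of $\ell^2(Y)$. Put $f := \wh{\xi}$. Then
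\[f\circ T^{g^{-1}} = \wh{\pi(g)\xi} \qquad (g \in \G).\]
Choose $t > 0$ so large that the set $A := \{f > t\}$ satisfies (i).

Now let $(r_l)_l$ satisfy $r_{l+1}\le Cr_l$ for all $l$. Fix $k \ge \max\{2C,r_1,t\}$, and write $p := p(k,\delta_k)$ and $m := m(k,\delta_k)$. For $i = 1,\dots,m$, the interval $[k^{i-1}N_k,\ k^iN_k/2]$ contains a term $n_i$ of our sequence. These terms are at least $N_k$ apart and lie in the range covered by the proposition. By (i$^\prime$), the vectors $e_i := e_{k,n_i}$ are orthonormal. So the events
\[U_i := \{\wh{e_i} > 2k/\delta_k\} \qquad (1\le i \le m)\]
are independent, and each has probability $p$.

For $g \in B_{n_i}$, write
\[\pi(g)\xi = \langle \pi(g)\xi,e_i\rangle e_i + \eta_{i,g},\]
so that $\eta_{i,g}$ is orthogonal to $e_i$ and has norm at most $1$. Let $V_i$ be the event that $|\wh{\eta_{i,g}}| > k$ for more than $|B_{n_i}|/k$ of the elements $g \in B_{n_i}$. It is independent of $U_i$. The Gaussian tail bound and Markov's inequality give $\mu(V_i) \le 2ke^{-k^2/2}$. If $x \in U_i\setminus V_i$, then (ii$^\prime$) shows that $f(T^{g^{-1}}x) > 2k - k \ge t$ for all but at most $2|B_{n_i}|/k$ of the elements $g \in B_{n_i}$. Balls are symmetric, and therefore
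\begin{equation}\label{eq:large}
\frac{1}{|B_{n_i}|}\sum_{g \in B_{n_i}}1_A(T^gx) \ge 1 - \frac{2}{k} \qquad (x \in U_i\setminus V_i).
\end{equation}

We must check that most points lie in one of these sets. Since $mp \ge 2^k$, the inequalities of Chebyshev and Markov give
\[\mu\Big\{\sum_{i=1}^m 1_{U_i} \le \frac{mp}{2}\Big\} \le 2^{2-k} \qquad \hbox{and} \qquad \mu\Big\{\sum_{i=1}^m 1_{U_i\cap V_i} \ge \frac{mp}{2}\Big\} \le 4ke^{-k^2/2}.\]
A point outside both of these events belongs to some $U_i\setminus V_i$. Both bounds are summable in $k$. By the Borel--Cantelli lemma, almost every $x$ satisfies the inequality in~\eqref{eq:large} for all sufficiently large $k$, each time at some radius $n_i\ge N_k\ge k$ from our sequence. Hence the limit supremum in (ii) is $1$.

The map $x\mapsto -x$ preserves $\mu$, commutes with $T$, and exchanges $A$ with the set $\{f < -t\}$. So the averages of that set also have limit supremum $1$ almost everywhere. It is disjoint from $A$, and so the limit infimum in (ii) is $0$.
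\end{proof}

\begin{rmk}
The centred Hardy--Littlewood maximal operator on $\G$ is not of weak type $(p,p)$ for any finite $p$, even if the radii are restricted to powers of two. Indeed, since $\G$ is amenable, such an inequality would transfer to $(X,\mu,T)$ as in~\cite{Cal68}. It would bound the measure of the set where some ball average of $1_A$ exceeds $1/2$ by a constant multiple of $\mu(A)$. But that set has full measure, while $\mu(A)$ is as small as we please.
\end{rmk}

\begin{rmk}
Divergence occurs in every essentially free measure-preserving action of $\G$ on a standard probability space. Given such an action and an integer $j$, consider the sets $A$ for which the supremum of the ball averages of $1_A$ over radii $n\ge j$ exceeds $1-1/j$ on a set of measure greater than $1-1/j$. This property is witnessed by finitely many translates of $A$, so it defines an open subset of the measure algebra. Every free action weakly contains the Bernoulli shift~\cite{AbeWei13}, so by the theorem this open subset contains sets of arbitrarily small measure. It is also closed under enlarging $A$, so it is dense. By Baire's theorem, applied also to complements, a generic set has limit supremum $1$ and limit infimum $0$ almost everywhere. This category argument is due to del Junco and Rosenblatt~\cite{dJuRos79}.
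\end{rmk}

Our group grows almost exponentially over long ranges of radii, and Step 2 relies on a generating set in which changes of sign cost nothing. It would be good to know whether divergence can occur for every generating set of some group of intermediate growth, whether it can occur when $|B_n| \le \exp(Cn^\alpha)$ for some $\alpha < 1$, and what happens in the first Grigorchuk group itself.

The theorem also leaves open whether~\eqref{eq:aves} converges in $L^2$ for every action of every group of subexponential growth. A counterexample would need balls that do not form a F\o lner sequence, and the estimates above are too coarse to produce those.

\end{document}
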